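\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\sS}{\mathsf S}
\newcommand{\sL}{\mathsf L}
\newcommand{\Var}{{\bf Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\law}{\stackrel{law}{\longrightarrow}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Berry's Logarithmic Law for the Nodal Length of Monochromatic Waves on Arithmetic Surfaces}
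\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the total nodal length $L_\lambda$ of the Gaussian monochromatic random wave with spectral window $[\lambda,\lambda+1]$ on a compact hyperbolic surface $\M$ attached to a maximal order in a rational quaternion algebra. We prove that, as $\lambda\to\infty$ outside a set of density zero, $\Var(L_\lambda)\sim \frac{{\rm Area}(\M)}{256\pi}\log\lambda$, as predicted by Berry (2002), and that $L_\lambda$ satisfies a Central Limit Theorem. The best earlier bound on this variance was $O(\lambda/\log\lambda)$, due to Stecconi and Todino (2026). Berry's asymptotic was known only on balls of about $(\log\lambda)^{1/25}$ wavelengths, by Dierickx, Nourdin, Peccati and Rossi (2020). We also obtain it at all intermediate scales, for most centres. The main point is that the second Wiener chaos has bounded variance on average over $\lambda$. We control this chaos by a negative Sobolev norm of the remainder in the local Weyl law, and that norm by a quantum variance estimate which is uniform in the test function.
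\end{abstract}

\section{Introduction}

Let $\M$ be a compact hyperbolic surface of area $V$, and let $\phi_\lambda$ be the Gaussian {\bf monochromatic random wave} built from the eigenfunctions of $\M$ with frequency in $[\lambda,\lambda+1]$ (definitions are given in \S\ref{ss:overview}). This paper is about the fluctuations of the length of the {\em whole} {\bf nodal set} of $\phi_\lambda$. Berry \cite{B77,B02} proposed random waves as a model for the eigenfunctions of chaotic systems. From a computation in the plane he predicted that the nodal length at frequency $\lambda$, whose mean is of order $\lambda$, has variance
\begin{equation}\label{e:berry}
(1+o(1))\,\frac{V}{256\pi}\log\lambda .
\end{equation}

Our main result, Theorem \ref{t:main}, is that \eqref{e:berry} holds for $\phi_\lambda$, together with a Central Limit Theorem (CLT), on an infinite family of arithmetic hyperbolic surfaces, for all $\lambda$ outside a set of density zero. No unproved hypothesis is used. As far as we know, the order of this variance had not been determined on any negatively curved surface.

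The proof has three parts: (i) an analysis of the {\bf Wiener chaoses} of order at least four, which produce \eqref{e:berry}; (ii) a bound for the second chaos in terms of the $H^{-1/2}$ norm of the remainder in the {\bf local Weyl law}; and (iii) a {\bf quantum variance} estimate for Hecke--Maass forms, which shows that this norm is typically $O(\lambda^{-1/2})$. Only (iii) uses arithmetic.

The difficulty lies in (ii) and (iii). The precise size of nodal fluctuations is known on the sphere \cite{W,MRW}, on the torus \cite{KKW,MPRW} and in the plane \cite{NPR}. In these cases the field is homogeneous, and the second chaos vanishes up to a boundary term. This is {\bf Berry's cancellation}, without which the variance would be of order $\lambda$. On a hyperbolic surface the field is not homogeneous, and the second chaos survives to an extent governed by the Weyl remainder (see \cite{ST1}). The general bounds for that remainder, due to B\'erard \cite{Be} and Keeler \cite{Ke}, save one logarithm. To reach \eqref{e:berry} we have to save almost $\lambda^{1/2}$.

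We write $A\ll B$ for $A=O(B)$. Implied constants may depend on the surface and on fixed test functions.

\subsection{Overview and main results}\label{ss:overview}

Let $\M$ be a closed, connected, oriented surface of curvature $-1$, and let $r_0$ be the minimum of $1$ and its injectivity radius. Fix a real orthonormal basis $\{f_j\}$ of $L^2(\M)$ with $\Delta f_j+\lambda_j^2f_j=0$ and $0=\lambda_0<\lambda_1\le\cdots$. The monochromatic random wave, introduced by Zelditch \cite{Z}, is
\[
\phi_\lambda:=\sqrt{\frac{2\pi}{\lambda}}\sum_{\lambda_j\in[\lambda,\lambda+1]}\xi_jf_j ,
\]
with independent standard Gaussian $\xi_j$. Its law does not depend on the basis, and the normalising factor has no effect on its zeros. For a bounded real function $\psi$ we put
\[
L_\lambda(\psi):=\int_{\phi_\lambda^{-1}(0)}\psi\,d\mathcal H^1,
\]
so that $L_\lambda:=L_\lambda(1)$ is the {\bf total nodal length}. We write $L_\lambda(\psi)[q]$ for the projection of $L_\lambda(\psi)$ on the $q$th Wiener chaos.

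Two kinds of results were known, both for surfaces without conjugate points. For the total length, Canzani and Hanin \cite{CH} proved $\Var(L_\lambda)\ll\lambda^{3/2}$. Stecconi and Todino \cite{ST2} improved this to $\lambda/\log\lambda$ and left the true order open; see also the survey \cite{W2}. On small balls, Dierickx, Nourdin, Peccati and Rossi \cite{DNPR} proved Berry's asymptotic and a CLT by coupling $\phi_\lambda$ with the planar wave. Their balls have radius $r_\lambda/\lambda$, where $r_\lambda\to\infty$ and $r_\lambda^{25}/(\log r_\lambda)^4=o(\log\lambda)$.

\begin{definition}
Let $\OO$ be a maximal order in an indefinite quaternion division algebra over $\mathbb Q$ of discriminant $D$, and let $\Gamma$ be its group of elements of norm one. Suppose that $D$ has a prime factor $\equiv1\pmod 4$ and a prime factor $\equiv 1\pmod 3$, so that $\Gamma/\{\pm1\}$ is torsion free. We call the compact surface $\M=\Gamma\backslash\HH$ a {\bf Shimura curve}.
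\end{definition}

\begin{theorem}[\bf Berry's law for the total nodal length]\label{t:main}
Let $\M$ be a Shimura curve. There is a set $\mathcal E\subset[1,\infty)$ with $|\mathcal E\cap[\Lambda,2\Lambda]|\ll\Lambda\log\log\Lambda/\log\Lambda$ for large $\Lambda$, such that, as $\lambda\to\infty$ outside $\mathcal E$,
\[
\Var(L_\lambda)\sim\frac{V}{256\pi}\log\lambda
\qquad\text{and}\qquad
\frac{L_\lambda-\E[L_\lambda]}{\Var(L_\lambda)^{1/2}}\law\mathcal N(0,1).
\]
The same holds for $L_\lambda(\psi)$, for every non-zero $\psi\in C^\infty(\M)$, with $\int\psi^2$ in place of $V$ and the same set $\mathcal E$. Moreover,
\begin{equation}\label{e:mean}
\frac1\Lambda\int_\Lambda^{2\Lambda}\Big|\Var(L_\lambda)-\frac V{256\pi}\log\lambda\Big|\,d\lambda=o(\log\Lambda).
\end{equation}
\end{theorem}

By linearity in $\psi$, the centred nodal measure divided by $(\log\lambda/256\pi)^{1/2}$ converges to white noise on $\M$, in the sense of finite-dimensional distributions. The first example is $D=26$, a surface of genus two, for which the variance is asymptotic to $\frac1{64}\log\lambda$.

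The next statement covers the scales between those of \cite{DNPR} and Theorem \ref{t:main}.

\begin{theorem}[\bf Berry's law at all scales]\label{t:balls}
Let $\M$ be a Shimura curve, and let $\lambda\mapsto r_\lambda$ be measurable, with $r_\lambda\to\infty$ and $r_\lambda\le r_0\lambda/4$. There is a set $\mathcal G$ of pairs $(\lambda,x_0)$, whose complement in $[\Lambda,2\Lambda]\times\M$ has measure $o(\Lambda)$, with the following property. If $B$ is the ball of centre $x_0$ and radius $r_\lambda/\lambda$, then, as $\lambda\to\infty$ with $(\lambda,x_0)\in\mathcal G$,
\[
\Var\big(L_\lambda(\one_B)\big)\sim\frac{{\rm Area}(B)}{256\pi}\log r_\lambda
\qquad\text{and}\qquad
\frac{L_\lambda(\one_B)-\E[L_\lambda(\one_B)]}{\Var(L_\lambda(\one_B))^{1/2}}\law\mathcal N(0,1).
\]
\end{theorem}

For $r_\lambda=o(\lambda)$ the rescaled length $\lambda L_\lambda(\one_B)$ thus has variance $\sim r_\lambda^2\log r_\lambda/256$, the expression found in \cite{NPR,DNPR}.

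\subsection{Berry's cancellation and quantum variance}

The {\bf jet} of a function $f$ is the section $Jf:=(f,\sqrt2\,\nabla f/\lambda)$ of the bundle $E:=\R\oplus T\M$. Let $I$ be the identity of $E$, and write the covariance matrix of $J\phi_\lambda(x)$ as
\begin{equation}\label{e:defa}
\sigma^2I+a(x),\qquad \sigma^2:=\frac{2\pi}{\lambda V}\,\#\{j:\lambda\le\lambda_j\le\lambda+1\}.
\end{equation}
The matrix $a=a_\lambda$ is the remainder in the local Weyl law, with the contribution of the global counting function removed. We measure it by
\[
\D(\lambda):=\lambda\,\|a_\lambda\|_{H^{-1/2}(\M)}^2 .
\]

\begin{theorem}[\bf Berry's cancellation]\label{t:cancel}
{\rm (1)} On every compact hyperbolic surface, for $\psi\in C^\infty(\M)$, large $\lambda$ and $2/\lambda\le r\le r_0/4$,
\[
\Var\big(L_\lambda(\psi)[2]\big)\ll1+\D(\lambda),\qquad
\int_\M\Var\big(L_\lambda(\one_{B(x_0,r)})[2]\big)\,dx_0\ll r^2(1+\D(\lambda)).
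\]
{\rm (2)} On a Shimura curve, $\int_\Lambda^{2\Lambda}\D(\lambda)\,d\lambda\ll\Lambda$ for large $\Lambda$.
\end{theorem}

For comparison, the uniform bound $a\ll1/\log\lambda$ of \cite{Ke} gives only $\D(\lambda)\ll\lambda/\log^2\lambda$. Part (2) is deduced from the following estimate.

\begin{theorem}[\bf Uniform quantum variance bound]\label{t:qv}
Let $\M$ be a Shimura curve and let the $f_j$ be Hecke eigenfunctions. For $\Lambda\ge2$ and $T\ge1$,
\begin{equation}\label{e:qv1}
\sum_{\lambda_j\le\Lambda}\ \sum_{0<\lambda_k\le T}\Big(\int_\M f_j^2f_k\Big)^2\ll\min(T,\Lambda)\,\Lambda\log\Lambda .
\end{equation}
If $Q$ is a fixed symmetric $2$-tensor with zero trace and zero divergence, then
\begin{equation}\label{e:qv2}
\sum_{\lambda_j\le\Lambda}\Big(\int_\M Q(\nabla f_j,\nabla f_j)\Big)^2\ll\Lambda^5\log\Lambda .
\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] For a {\em fixed} test function the quantum variance is known asymptotically, by Luo, Sarnak and Zhao \cite{LS,SZ} on the modular surface and by Nelson \cite{Ne} on Shimura curves. We need all frequencies $T$ at once, and we cannot afford to lose a factor $\Lambda^\epsilon$. From \cite{Ne} we take the idea of expressing the variance as the norm of a theta function and splitting off the trace. Theta functions are combined with lattice point counting to bound fourth moments in \cite{KS,KNS,St}. Analytic continuation as a way of removing an exponentially small weight comes from Bernstein and Reznikov \cite{BR}; a test function with a similar purpose is used in \cite{St}.

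\item[(b)] Our treatment of the chaoses of order at least four follows the scheme of \cite{NPR,DNPR}, with a positivity argument in place of pointwise decay of the covariance. Chaos expansions of nodal volumes for inhomogeneous fields were developed in \cite{ST1}.

\item[(c)] We do not know whether $\mathcal E$ can be taken empty. The proof gives the conclusions of Theorem \ref{t:main} along any sequence with $\D(\lambda)=o(\log\lambda)$, on any compact hyperbolic surface. To obtain this for every $\lambda$ by our method, one would need quantum variance bounds in intervals of length one. The shortest intervals treated so far, on the modular surface, have length about $\lambda^{1/5}$ \cite{Ju,SC}.
\end{itemize}
\end{remark}

\subsection{Plan}

In \S\ref{s:est} we study smoothed spectral projectors and state two technical estimates. In \S\ref{s:main} we deduce Theorems \ref{t:main}, \ref{t:balls} and \ref{t:cancel} from these and from Theorem \ref{t:qv}. The technical estimates are proved in \S\ref{s:tech}. Theorem \ref{t:qv} is proved in \S\ref{s:qv}, which is independent of the other sections.

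\section{Some estimates}\label{s:est}

In this section $\M$ is any compact hyperbolic surface and $\lambda$ is large. We write $d=d(x,y)$ for the distance, $|\cdot|$ for the Euclidean norm of a tensor, and $\|\cdot\|$ for the $L^2$ norm. Sobolev norms are $\|b\|_s:=\|(1+\nabla^*\nabla)^{s/2}b\|$, and $P_T$ is the spectral projector of $\nabla^*\nabla$ on $[0,T^2]$.

\subsection{Smooth and sharp spectral windows}

For a real sequence $c=(c_j)$, put
\[
K_c(x,y):=\frac{2\pi}\lambda\sum_jc_j\,J_j(x)\otimes J_j(y),\qquad J_j:=Jf_j .
\]
The covariance kernel $K$ of $J\phi_\lambda$ corresponds to $c_j=\one_{[\lambda,\lambda+1]}(\lambda_j)$. Write $\lambda_j^2=\frac14+t_j^2$, with $t_j\ge0$ when $\lambda_j\ge\frac12$, and put $s_j:=t_j-\lambda$. For a function $\rho$ on $\R$, we write $K_\rho$ for the kernel with $c_j=\rho(s_j)$. By convention $\rho(s_j)=0$ for the finitely many $j$ with $\lambda_j<\frac12$.

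Fix an even Schwartz function $\chi\ge0$ of integral one, positive on $[-1,1]$, with Fourier transform supported in $[-r_0/2,r_0/2]$. A {\bf majorant} is a non-negative Schwartz function with Fourier transform supported in this interval. Every bounded, rapidly decreasing function $w$ is dominated by a majorant: convolve $s\mapsto\sup_{|s'-s|\le1}|w(s')|$ with a multiple of $\chi$.

We use standard properties of the spherical function $p_t(r):=P_{-1/2+it}(\cosh r)$, which follow from Mehler's integral formulas. First, $|p_t^{(l)}(r)|\ll_l(1+|t|)^l$. Second, for $t\ge1$ and $tr\ge1$,
\begin{equation}\label{e:sph}
p_t(r)=\sum_\pm\frac{e^{\pm i(tr-\pi/4)}}{\sqrt{2\pi t\sinh r}}\,(1+A_\pm(t,r)),\qquad
|\partial_t^k\partial_r^lA_\pm|\ll_{k,l}t^{-1-k}\min(r,1)^{-1-l}.
\end{equation}
For $1/\lambda\le d<r_0$, use orthonormal frames at $x$ and $y$ which are parallel along the geodesic from $x$ to $y$ and whose first vector is tangent to it. Define the model kernel
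\[
K^\circ(x,y):=\sqrt{\frac2{\pi\lambda d}}\;M\Big(\lambda d-\frac\pi4\Big),\qquad
M(\vartheta):=\begin{pmatrix}\cos\vartheta&-\sqrt2\sin\vartheta&0\\ \sqrt2\sin\vartheta&2\cos\vartheta&0\\0&0&0\end{pmatrix},
\]
and set $K^\circ:=0$ for other values of $d$.

\begin{lemma}\label{l:smooth}
Let $\rho$ be real, with $|\rho(s)|\le C_N(1+|s|)^{-N}$ for all $N$, and with Fourier transform supported in $[-\tau,\tau]$, where $1\le\tau\le\frac1{100}\log\lambda$. Then, with $O$-constants depending only on $\M$ and the $C_N$:
\begin{itemize}
\item[\rm(i)] $|K_\rho(x,y)|\le C\|\rho\|_{L^1}(1+\lambda d)^{-1/2}+O(e^\tau\lambda^{-1/2})$, where $C$ is absolute;
\item[\rm(ii)] $K_\rho=(\int\rho)K^\circ+O((\lambda d)^{-3/2}+e^\tau\lambda^{-1/2})$ for $d\ge1/\lambda$;
\item[\rm(iii)] the section $K_\rho(x,x)-(\int\rho)I$ is $O(e^\tau\lambda^{-1/2})$ in $L^\infty$ and $O(e^\tau\lambda^{-3/5})$ in $H^{-1/2}$.
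\end{itemize}
\end{lemma}

\begin{proof}
Selberg's pre-trace formula \cite{Iw}, for $h(t)=\rho(t-\lambda)+\rho(-t-\lambda)$, reads
\[
\frac{2\pi}\lambda\sum_jh(t_j)f_j(x)f_j(y)=\sum_{\gamma\in\pi_1(\M)}k(d_\HH(x,\gamma y)),\qquad
k(r)=\frac1\lambda\int_\R\rho(t-\lambda)p_t(r)\,t\tanh(\pi t)\,dt,
\]
and $k(r)=0$ for $r>\tau$. Apply $J$ in both variables. The left side becomes $K_\rho+O(\lambda^{-N})$ for every $N$. Here we use that $\rho$ decays rapidly in the strip $|{\rm Im}\,s|\le\frac12$, up to a factor $e^\tau$. There are $O(e^\tau)$ terms on the right, and in the frames above each becomes
\begin{equation}\label{e:jet}
\begin{pmatrix}k&\sqrt2k'/\lambda&0\\-\sqrt2k'/\lambda&-2k''/\lambda^2&0\\0&0&-2k'/(\lambda^2\sinh r)\end{pmatrix}.
\end{equation}
The range $|t-\lambda|>\lambda/2$ is negligible. By \eqref{e:sph}, a term with $r\ge r_0$ is $O(\lambda^{-1/2})$. At most one term has $r<r_0$, and then $r=d$. This gives (i). Inserting $e^{i(t-\lambda)r}=1+O(|t-\lambda|r)$ in that term gives (ii). At $r=0$ the matrix \eqref{e:jet} is $(\int\rho)I+O(1/\lambda)$, because $p_t''(0)=-\frac12(t^2+\frac14)$. This gives the $L^\infty$ bound in (iii).

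For the $H^{-1/2}$ bound, localise $x$ by a fixed partition of unity. Up to a negligible error, the term of $\gamma\ne1$ is $\lambda^{-1/2}\sum_\pm e^{\pm i\lambda r(x)}B_\pm(x)$, where $r(x)=d_\HH(x,\gamma x)$ and the $B_\pm$ are bounded in $C^1$, uniformly in $\gamma$. Let $\ell$ be the translation length of $\gamma$, and $\varrho$ the signed distance from $x$ to its axis. Then $\sinh(r/2)=\cosh\varrho\,\sinh(\ell/2)$. Hence
\[
|\partial_\varrho r|=2\tanh(r/2)|\tanh\varrho|\gg\min(1,|\varrho|),\qquad |\partial^2_\varrho r|\ll1 .
\]
Cut $e^{\pm i\lambda r}B_\pm$ smoothly at $|\varrho|\asymp\eta:=\lambda^{-2/5}$. The inner part has $L^2$ norm $O(\eta^{1/2})$. One integration by parts in $\varrho$ shows that the outer part has $H^{-1}$ norm $O(\lambda^{-1}\eta^{-2})$. So $e^{\pm i\lambda r}B_\pm$ is $O(\lambda^{-1/5})$ in $H^{-1}$, and by interpolation $O(\lambda^{-1/10})$ in $H^{-1/2}$. It remains to sum over $\gamma$.
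\end{proof}

For $100/\log\lambda\le\delta\le1$, put
\[
\rho_\delta:=\one_{[0,1]}*\delta^{-1}\chi(\cdot/\delta),\qquad \eps_j:=\one_{[\lambda,\lambda+1]}(\lambda_j)-\rho_\delta(s_j),
\]
so that $K=K_{\rho_\delta}+K_\eps$. Since $\chi$ decays rapidly and $\lambda_j-t_j\ll1/\lambda_j$, there is a fixed majorant $\omega$ such that
\begin{equation}\label{e:edge}
|\eps_j|\,(1+|\lambda_j-\lambda|)^4\le\omega_\delta(s_j),\qquad \omega_\delta(s):=\omega(s/\delta)+\omega((s-1)/\delta).
\end{equation}
Lemma \ref{l:smooth} applies to $\rho_\delta$ and $\omega_\delta$ with $\tau=1/\delta$, uniformly in $\delta$. {\em Except in the proof of Lemma \ref{l:L4}, we take $\delta=100/\log\lambda$}, so that $e^\tau=\lambda^{1/100}$.

Part (iii) for $\omega_\delta$, followed by integration and by Cauchy--Schwarz, gives
\begin{equation}\label{e:edge2}
\sum_j|\eps_j|(1+|\lambda_j-\lambda|)^4|J_j(x)|^2\ll\delta\lambda,\qquad \sum_j|\eps_j|\ll\delta\lambda,\qquad |K_\eps(x,y)|\ll\delta .
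\end{equation}
Adding the estimates for $\rho_\delta$, we recover the bounds of B\'erard and Keeler:
\begin{equation}\label{e:keeler}
K(x,x)=I+O(\delta),\qquad \sigma^2=1+O(\delta),\qquad |K(x,y)|\ll(1+\lambda d)^{-1/2}+\delta .
\end{equation}
Finally we split the remainder in \eqref{e:defa} as $a=a'+a''$, where
\begin{equation}\label{e:split}
a''(x):=K_\eps(x,x)-\bar\eps I,\qquad \bar\eps:=\frac{2\pi}{\lambda V}\sum_j\eps_j\ll\delta .
\end{equation}
The other part is $a'=K_{\rho_\delta}(x,x)-cI$, where $c$ is the mean over $\M$ of the upper left entry of $K_{\rho_\delta}(x,x)$. By Lemma \ref{l:smooth}(iii),
\begin{equation}\label{e:aprime}
\|a'\|_{L^\infty}\ll\lambda^{-0.49},\qquad \|a'\|_{-1/2}\ll\lambda^{-1/2}.
\end{equation}

\subsection{Matrix elements of rough sections}

For a real section $b$ of $E\otimes E$, put
\[
b_{jk}:=\int_\M\la b,J_j\otimes J_k\ra,\qquad \|b\|_*^2:=\|b\|_{-1/2}^2+\lambda^{-1/2}\|b\|^2 .
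\]
The next two statements are proved in \S\ref{s:tech}. The first is an analogue of the velocity averaging lemma of kinetic theory \cite{GLPS}. Its second part will control the terms of the second chaos that are non-linear in $a$.

\begin{proposition}\label{p:HS}
{\rm(i)} If $w\ge0$ is a fixed bounded, rapidly decreasing function and $1\le H\le\sqrt\lambda$, then
\[
\sum_jw(s_j)\sum_{|\lambda_k-\lambda|\le H}b_{jk}^2\ll\lambda H\|b\|_*^2 .
\]
{\rm(ii)} The function $x\mapsto\la b(x),K_\eps(x,x)\ra$ has $H^{-1/2}$ norm $O(\|b\|_*)$.
\end{proposition}

\begin{lemma}\label{l:sob}
{\rm(i)} If $g\ge0$, then $\iint g(x)g(y)\,d(x,y)^{-1}dx\,dy\ll\|g\|_{-1/2}^2$.

{\rm(ii)} If $r\le r_0/4$, then $\int_\M\|\one_{B(x_0,r)}b\|_*^2\,dx_0\ll r^2\|b\|_*^2$.
\end{lemma}

\section{Proof of Theorems \ref{t:main}, \ref{t:balls} and \ref{t:cancel}}\label{s:main}

\subsection{Preparation}

Here $\M$ is still an arbitrary compact hyperbolic surface. We first check that the nodal length is square integrable. Interior elliptic estimates on balls of radius $1/\lambda$ and \eqref{e:keeler} give $\E|\nabla^2\phi_\lambda(x)|^2\ll\lambda^4$. So $(\phi_\lambda(y)-\phi_\lambda(x))/(\lambda d)$ differs from a unit directional derivative of $\phi_\lambda/\lambda$ at $x$ by $O(\lambda d)$ in $L^2(\mathbb P)$. By \eqref{e:keeler}, there is a constant $c_0>0$ such that
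\[
\det{\rm Cov}(\phi_\lambda(x),\phi_\lambda(y))\gg(\lambda d)^2\qquad\text{for }\lambda d\le c_0 .
\]
Conditioning does not increase the variance of $\nabla\phi_\lambda$, which is $O(\lambda^2)$. The Kac--Rice formula \cite[Chapter 6]{AW} therefore gives, for every Borel set $S$ of diameter at most $c_0/\lambda$,
\begin{equation}\label{e:cell}
\E[L_\lambda(\one_S)^2]\ll\lambda^2\iint_{S\times S}\frac{dx\,dy}{\lambda d}\ll\lambda^{-2}.
\end{equation}

Next we write down the chaos expansion. Let $n_\Sigma$ be the centred Gaussian density on $\R^3$ with covariance $\Sigma$ close to $I$, and put
\[
G(\Sigma,m):=\int_{\R^2}|p|\,n_\Sigma((0,p)-m)\,dp=\sum_{q\text{ even}}\la G_q(\Sigma),m^{\otimes q}\ra .
\]
The symmetric tensors $G_q(\Sigma)$ are smooth in $\Sigma$. Since $|G(\Sigma,m)|\le Ce^{C|m|^2}$ for complex $m$, Cauchy's estimates give $|G_q(\Sigma)|\le C^{q+1}/\sqrt{q!}$. Identifying tensors with polynomials in $m=(s,p)\in\R\times\R^2$, we have $G(I,m)=\frac12e^{-s^2/2}(1+|p|^2/4-|p|^4/64+\cdots)$. Hence
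\begin{equation}\label{e:G}
G_2(\sigma^2I)=\frac{|p|^2-2s^2}{8\sigma^2},\qquad G_4(I)=\frac{8s^4-8s^2|p|^2-|p|^4}{128}.
\end{equation}
If $\phi_\lambda$ is shifted by a deterministic combination $h$ of the eigenfunctions in the window, then by Kac--Rice the mean of $L_\lambda(\psi)$ becomes $\frac\lambda{\sqrt2}\int\psi\, G(K(x,x),Jh(x))\,dx$. By the Cameron--Martin formula, the $q$th chaos is the Wick ordering of the part of this expression of degree $q$ in $h$. Thus the odd chaoses vanish, and for even $q$
\begin{equation}\label{e:chaos}
L_\lambda(\psi)[q]=\frac\lambda{\sqrt2}\int_\M\psi(x)\,\big\la G_q(K(x,x)),{:}J\phi_\lambda(x)^{\otimes q}{:}\big\ra\,dx .
\end{equation}
In particular, for $q\ge2$,
\begin{equation}\label{e:cov}
\E\big[L_\lambda(\psi)[q]\,L_\lambda(\psi')[q]\big]=\frac{\lambda^2q!}2\iint\psi(x)\psi'(y)\big\la G_q(K(x,x)),K(x,y)^{\otimes q}G_q(K(y,y))\big\ra .
\end{equation}

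For the rest of this subsection we treat two cases together. Either $\psi\ne0$ is fixed and smooth, $B=\M$ and $r=1$; or $\psi=\one_B$, where $B$ is a ball of radius $r\le r_0/4$ with $\lambda r\to\infty$. Estimates are uniform in the centre of $B$. Put $\mathcal V:=r^2\log(\lambda r)$.

\begin{lemma}\label{l:L4}
One has $\lambda^2\iint_{B\times B}|K-K^\circ|^4=o(\mathcal V)$ and $\lambda^2\iint_{B\times B}|K|^4\ll\mathcal V$.
\end{lemma}

\begin{proof}
Expanding the fourth power gives
\[
\iint_{B\times B}|K_c|^4=\Big(\frac{2\pi}\lambda\Big)^4\sum_{j,k,l,m}c_jc_kc_lc_m\Big(\int_B\la J_j,J_k\ra\la J_l,J_m\ra\Big)^2 .
\]
So the left side can only increase when $c$ is replaced by a sequence dominating $|c|$; this is a form of Schur's product theorem. Take $\delta>0$ fixed. By \eqref{e:edge} and Lemma \ref{l:smooth}(i),
\[
\lambda^2\iint_{B\times B}|K-K_{\rho_\delta}|^4\le\lambda^2\iint_{B\times B}|K_{\omega_\delta}|^4\le C\delta^4\mathcal V+O_\delta(r^4).
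\]
By Lemma \ref{l:smooth}(i)--(ii), $\lambda^2\iint_{B\times B}|K_{\rho_\delta}-K^\circ|^4=O_\delta(r^2)$. The first claim follows, since $\delta$ is arbitrary. The second follows from the first and the definition of $K^\circ$.
\end{proof}

\begin{proposition}\label{p:high}
As $\lambda\to\infty$, one has $\sum_{q\ge6}\Var(L_\lambda(\psi)[q])=o(\mathcal V)$ and
\[
\Var(L_\lambda(\psi)[4])\sim\frac{\|\psi\|^2}{256\pi}\log(\lambda r),\qquad
\frac{L_\lambda(\psi)[4]}{\Var(L_\lambda(\psi)[4])^{1/2}}\law\mathcal N(0,1).
\]
\end{proposition}

\begin{proof}
{\it Step 1: orders $q\ge6$.} Fix a large $R$. Partition $B$ into $O(\lambda^2r^2)$ cells of diameter at most $c_0/\lambda$, each of which is within distance $R/\lambda$ of $O_R(1)$ others. Expand the variance of $\sum_{q\ge6}L_\lambda(\psi)[q]$ over pairs of cells. By \eqref{e:cell} and Cauchy--Schwarz, the pairs within distance $R/\lambda$ contribute $O_R(r^2)$. On the other pairs $|K|\ll R^{-1/2}+\delta$, by \eqref{e:keeler}. By \eqref{e:cov} and Lemma \ref{l:L4}, they contribute at most
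\[
\lambda^2\iint_{B\times B,\ d\ge R/\lambda}\ \sum_{q\ge6}(C|K|)^q\ll(R^{-1}+\delta^2)\,\mathcal V .
\]
Let $\lambda\to\infty$ and then $R\to\infty$.

{\it Step 2: the variance for $q=4$.} By \eqref{e:keeler}, Lemma \ref{l:L4} and H\"older's inequality, replacing $K(x,x)$ and $K(y,y)$ by $I$, and $K(x,y)$ by $K^\circ$, changes \eqref{e:cov} by $o(\mathcal V)$. What remains is
\begin{equation}\label{e:four}
\frac2{\pi^2}\iint_{1/\lambda\le d<r_0}\psi(x)\psi(y)\,\frac{A(\lambda d-\pi/4)}{d^2}\,dx\,dy,\qquad
A(\vartheta):=24\la G_4(I),M(\vartheta)^{\otimes4}G_4(I)\ra .
\end{equation}
The upper block of $M(\vartheta)$ is ${\rm diag}(1,\sqrt2)\,R_\vartheta\,{\rm diag}(1,\sqrt2)$, where $R_\vartheta$ is a rotation. By \eqref{e:G}, $A(\vartheta)=24\la P,R_\vartheta^{\otimes4}P\ra$, where
\[
P(X)=\tfrac1{32}(2X_1^4-4X_1^2X_2^2-X_2^4).
\]
The average of $P$ over rotations is $-|X|^4/256$, and the tensor $|X|^4$ has squared norm $64/24$. So $A$ is a trigonometric polynomial with mean $64/256^2=1/1024$.

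Now integrate in $y$ in polar coordinates about $x$. The non-constant terms of $A$ give bounded integrals. For smooth $\psi$, the inner integral is therefore $\frac{2\pi}{1024}\psi(x)\log\lambda+O(1)$. For a ball, and $x\in B$ at distance $s$ from $\partial B$, it is $\frac{2\pi}{1024}\log(\lambda r)+O(\log(2r/s))$. In both cases \eqref{e:four} equals $\frac{\|\psi\|^2}{256\pi}\log(\lambda r)+O(r^2)$.

{\it Step 3: the CLT.} For $c\ge0$, let $h_c$ be the symmetric tensor with entries
\[
\frac\lambda{\sqrt2}\Big(\frac{2\pi}\lambda\Big)^2\sqrt{c_jc_kc_lc_m}\int\psi\,\la G_4(K(x,x)),J_j\otimes J_k\otimes J_l\otimes J_m\ra .
\]
The kernel $h$ of $L_\lambda(\psi)[4]$ corresponds to the indicator of the window. By the fourth moment theorem \cite{NuP}, it suffices to show that its contractions satisfy $\|h\otimes_ph\|=o(\mathcal V)$ for $p=1,2,3$.

View $h_c$ as an operator from $(\ell^2)^{\otimes p}$ to $(\ell^2)^{\otimes(4-p)}$. Then $\|h_c\otimes_ph_c\|$ is the square of its Schatten $4$-norm. Decreasing $c$ multiplies the operator on both sides by diagonal operators of norm at most one. We may thus replace the window by a majorant $\omega\ge\one_{[-1,2]}$. Lemma \ref{l:smooth}(i) gives $|K_\omega|\ll(\lambda d)^{-1/2}$, so
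\[
\|h\otimes_ph\|^2\ll\iint_{B\times B}\Big(\int_B\frac{dz}{d(x,z)^{p/2}\,d(z,y)^{2-p/2}}\Big)^2dx\,dy\ll\iint_{B\times B}\Big(1+\Big|\log\frac rd\Big|\Big)^2\ll r^4 .
\]
This is $o(\mathcal V^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:cancel}}

{\it Step 1: two bounds for $a$.} We claim that
\begin{equation}\label{e:twobounds}
\lambda\|a\|_*^2\ll1+\D(\lambda),\qquad \lambda\iint\frac{|a(x)|^2|a(y)|^2}{d(x,y)}\,dx\,dy\ll1+\D(\lambda).
\end{equation}
By \eqref{e:aprime}, we have $\lambda\|a''\|^2_{-1/2}\ll1+\D(\lambda)$, and it suffices to prove \eqref{e:twobounds} with $a''$ in place of $a$. Let $b:=(1-P_{\sqrt\lambda})a''$. It is orthogonal to the parallel section $I$. By \eqref{e:split} and Proposition \ref{p:HS}(ii),
\[
\|b\|^2=\int\la b,K_\eps(x,x)\ra\ll\|b\|_*\ll\lambda^{-1/4}\|b\| .
\]
Hence $\|b\|^2\ll\lambda^{-1/2}$, and $\|a''\|_*^2\ll\|a''\|_{-1/2}^2+1/\lambda$. This is the first bound. Next,
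\[
|a''|^2=\la a'',K_\eps(x,x)\ra-\bar\eps\,{\rm tr}\,a''.
\]
So Proposition \ref{p:HS}(ii) gives $\||a''|^2\|_{-1/2}\ll\|a''\|_*$, and the second bound follows from Lemma \ref{l:sob}(i).

\medskip
{\it Step 2: proof of Part (1).} Let $\sum'$ denote summation over $\lambda_j,\lambda_k\in[\lambda,\lambda+1]$. By \eqref{e:chaos},
\[
\Var(L_\lambda(\psi)[2])=4\pi^2{\sum}'\,b_{jk}^2,\qquad b=\psi\,G_2(\sigma^2I+a).
\]
Since $a=O(\delta)$, Taylor's formula gives $b=b^0+b^1+b^2$, where
\[
b^0=\psi\,G_2(\sigma^2I),\qquad b^1=DG_2(\sigma^2I)(\psi a),\qquad |b^2|\ll|\psi||a|^2 .
\]
The linear map $DG_2(\sigma^2I)$ commutes with rotations, so it is a parallel bundle map. Proposition \ref{p:HS}(i) with $H=1$ gives $\sum'(b^1_{jk})^2\ll\lambda\|\psi a\|_*^2$. Inserting a majorant $\omega$ of the window gives
\[
{\sum}'(b^2_{jk})^2\ll\lambda^2\iint|b^2(x)||b^2(y)||K_\omega|^2\ll\lambda\iint|\psi(x)\psi(y)|\frac{|a(x)|^2|a(y)|^2}{d(x,y)} .
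\]
For smooth $\psi$, both sums are $O(1+\D(\lambda))$ by \eqref{e:twobounds}. For $\psi=\one_{B(x_0,r)}$, their integrals over $x_0$ are $O(r^2(1+\D(\lambda)))$, by \eqref{e:twobounds}, Lemma \ref{l:sob}(ii) and Fubini's theorem.

The term $b^0$ is treated by the classical cancellation. By \eqref{e:G} and Green's formula,
\[
4\sigma^2b^0_{jk}=\int\psi\Big(\frac{\nabla f_j\cdot\nabla f_k}{\lambda^2}-f_jf_k\Big)
=\Big(\frac{\lambda_k^2}{\lambda^2}-1\Big)\int\psi f_jf_k-\frac1{\lambda^2}\int f_j\,\nabla\psi\cdot\nabla f_k .
\]
For smooth $\psi$, Bessel's inequality in $j$ gives $\sum'(b_{jk}^0)^2\ll1/\lambda$. For a ball, the first term contributes $O(r^2/\lambda)$ in the same way. The second is then an integral over $\partial B$, and contributes
\[
\ll\iint_{\partial B\times\partial B}|K_\omega|^2\ll\frac r\lambda\log(\lambda r)\ll r^2 .
\]
This proves Part (1).

\medskip
{\it Step 3: the jet of a single eigenfunction.} Let now $\M$ be a Shimura curve, with a Hecke eigenbasis. For $j\ge1$ put $u_j:=f_j^2-1/V$ and
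\[
W_j:=(f_j,\sqrt2\,\nabla f_j/\lambda_j)^{\otimes2}-I/V .
\]
The scalar block of $W_j$ is $u_j$, and its mixed blocks are $\nabla u_j/(\sqrt2\lambda_j)$. Its tangent block is $(u_j+\Delta u_j/(2\lambda_j^2))\,g+S_j$, where $g$ is the metric and
\[
S_j:=\lambda_j^{-2}\big(2\,df_j\otimes df_j-|\nabla f_j|^2g\big).
\]
The tensor $S_j$ is trace free, and the eigenvalue equation gives ${\rm div}\,S_j=-du_j$. On a surface, the divergence is an elliptic operator on trace-free symmetric tensors. Hence
\[
\|S_j\|_{-1/2}\ll\|u_j\|_{-1/2}+\lambda_j^{-2}\sum_Q\Big|\int Q(\nabla f_j,\nabla f_j)\Big|,
\]
where $Q$ runs over a basis of its finite-dimensional kernel.

Elliptic estimates give $\|\nabla f_j\|_{L^4}\ll\lambda_j\|f_j\|_{L^4}$, so $\|\Delta u_j\|\ll\lambda_j^2\|f_j\|_{L^4}^2\ll\lambda_j^2(1+\|u_j\|)$. Splitting at frequency $\lambda_j$, we get
\[
\lambda_j^{-1}\|\nabla u_j\|_{-1/2}+\lambda_j^{-2}\|\Delta u_j\|_{-1/2}\ll\|u_j\|_{-1/2}+\lambda_j^{-1/2}(1+\|u_j\|).
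\]
Summing \eqref{e:qv1} over dyadic $T$, and letting $T\to\infty$ in \eqref{e:qv1}, give respectively
\[
\sum_{0<\lambda_j\le\Lambda}\|u_j\|_{-1/2}^2\ll\Lambda\log^2\Lambda,\qquad \sum_{0<\lambda_j\le\Lambda}\|u_j\|^2\ll\Lambda^2\log\Lambda .
\]
Together with \eqref{e:qv2}, Weyl's law and dyadic summation in $\lambda_j$, these bounds yield
\begin{equation}\label{e:W}
\sum_{0<\lambda_j\le\Lambda}\|W_j\|_{-1/2}^2\ll\Lambda\log^2\Lambda .
\end{equation}

\medskip
{\it Step 4: proof of Part (2).} For $\lambda_j\ge\frac12$ we have
\[
|J_j\otimes J_j-I/V-W_j|\ll\lambda^{-1}(1+|\lambda_j-\lambda|)^4|J_j|^2 .
\]
By \eqref{e:edge2} and \eqref{e:split}, $a''=\frac{2\pi}\lambda\sum_j\eps_jW_j+O(1/\lambda)$ uniformly on $\M$. By Cauchy--Schwarz, \eqref{e:edge2} and \eqref{e:aprime},
\[
\D(\lambda)\ll1+\frac1\lambda\Big(\sum_j|\eps_j|\Big)\sum_j|\eps_j|\,\|W_j\|^2_{-1/2}\ll1+\frac1{\log\lambda}\sum_j|\eps_j|\,\|W_j\|_{-1/2}^2 .
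\]
By \eqref{e:edge}, $\int_\Lambda^{2\Lambda}|\eps_j|\,d\lambda\ll(\log\Lambda)^{-1}(1+\lambda_j/\Lambda)^{-3}$. The two factors $1/\log\Lambda$ cancel the factor $\log^2\Lambda$ in \eqref{e:W}, and we obtain $\int_\Lambda^{2\Lambda}\D(\lambda)\,d\lambda\ll\Lambda$. \qed

\subsection{Proof of Theorems \ref{t:main} and \ref{t:balls}}

By Proposition \ref{p:high}, Theorem \ref{t:cancel}(1) and the orthogonality of the chaoses,
\[
\Var(L_\lambda(\psi))=\Big(\frac{\|\psi\|^2}{256\pi}+o(1)\Big)\log\lambda+O(\D(\lambda))
\]
for smooth $\psi$, as $\lambda\to\infty$ without restriction. With Theorem \ref{t:cancel}(2) this gives \eqref{e:mean}. Let
\[
\mathcal E:=\{\lambda\ge3:\D(\lambda)>\log\lambda/\log\log\lambda\}.
\]
Markov's inequality gives the stated bound on its measure. Outside $\mathcal E$, the difference $L_\lambda(\psi)-\E[L_\lambda(\psi)]-L_\lambda(\psi)[4]$ has variance $o(\log\lambda)$. Theorem \ref{t:main} now follows from Proposition \ref{p:high}.

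For Theorem \ref{t:balls}, put $r=r_\lambda/\lambda$, and let $\mathcal G$ be the set of pairs $(\lambda,x_0)$ for which $\Var(L_\lambda(\one_B)[2])\le r^2\sqrt{\log r_\lambda}$. By Theorem \ref{t:cancel} and Markov's inequality, its complement in $[\Lambda,2\Lambda]\times\M$ has measure
\[
\ll\int_\Lambda^{2\Lambda}\frac{1+\D(\lambda)}{\sqrt{\log r_\lambda}}\,d\lambda=o(\Lambda).
\]
On $\mathcal G$ the second chaos has variance $o(\mathcal V)$, and Proposition \ref{p:high} again concludes the proof. \qed

\section{Proof of technical estimates}\label{s:tech}

\subsection{Kernels of order $-1$}

\begin{lemma}\label{l:ker}
Let $N(x,y)$ be an integral kernel acting on a tensor bundle over $\M$. Suppose that, for all $s>0$ and $i,k\in\{0,1\}$, the integral of $|\nabla_x^i\nabla_y^kN|$ over $\{s\le d\le2s\}$ in either variable, with the other one fixed, is $O(s^{1-i-k})$. Then $|\la Nb,b\ra|\ll\|b\|_{-1/2}^2$. In particular this holds if $|\nabla^lN|\ll d^{-1-l}$ for $l\le2$.
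\end{lemma}

\begin{proof}
Cut $N$ smoothly into pieces $N_s$ supported where $d\asymp s$, with $s\ll1$ dyadic. Write $b=b_0+\nabla^*b_1$, where $b_0=P_{1/s}b$ and $b_1=\nabla(\nabla^*\nabla)^{-1}(1-P_{1/s})b$. Integration by parts and Schur's test give
\[
|\la N_sb,b\ra|\ll s\|b_0\|^2+s^{-1}\|b_1\|^2\ll s\|P_{1/s}b\|^2+s^{-1}\|(1-P_{1/s})b\|_{-1}^2 .
\]
In the sum over $s$, a component of $b$ of frequency $T$ receives total weight $O((1+T)^{-1})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:sob}]
For (i), dominate $1/d$ by a constant plus $1/d$ smoothly cut off to $d<r_0$, and apply Lemma \ref{l:ker}.

In (ii), the $L^2$ part of the norm is handled by Fubini's theorem. The operator $(1+\nabla^*\nabla)^{-1/2}$ is pseudodifferential of order $-1$, so its kernel $N$ satisfies $|\nabla^lN|\ll d^{-1-l}$. The integral of $\|\one_{B(x_0,r)}b\|_{-1/2}^2$ over $x_0$ is the quadratic form with kernel $m(d)N(x,y)$, where $m(d)={\rm Area}(B(x,r)\cap B(y,r))$. We have $m\ll r^2$, and $m=0$ for $d\ge2r$. For $d<2r$, one has $m'(d)=-2\sinh h$, where $h$ is half the length of the common chord, given by $\cosh r=\cosh h\cosh(d/2)$. So $m'$ is continuous, monotone and $O(r)$, and $\int|m''|\ll r$. Lemma \ref{l:ker} therefore applies to $r^{-2}m(d)N$.
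\end{proof}

\subsection{Proof of Proposition \ref{p:HS}}

{\it Part (i).} Choose a majorant $\omega\ge\max(w,\one_{[-2,2]})$. The sum to be estimated is at most
\begin{equation}\label{e:form}
\sum_{j,k}\omega(s_j)\,\omega(s_k/H)\,b_{jk}^2=\frac{\lambda^2}{4\pi^2}\iint\big\la b(x),(K_\omega\otimes K_{\omega(\cdot/H)})(x,y)\,b(y)\big\ra .
\end{equation}
Use the pre-trace formula as in Lemma \ref{l:smooth}. Since $H\le\sqrt\lambda$, the range $|t-\lambda|>\lambda/2$ is still negligible. Up to $O(\lambda^{-N})$, the kernel $H^{-1}K_{\omega(\cdot/H)}$ consists of a single term \eqref{e:jet}, is supported in $d\le r_0/2$, and is $O((\lambda d)^{-1/2})$. For $d\gg\lambda^{-1/2}$, by \eqref{e:sph}, it has the form
\[
\sum_\pm e^{\pm i\lambda d}B_\pm(x,y),\qquad |\nabla^lB_\pm|\ll_l(\lambda d)^{-1/2}d^{-l}.
\]
These bounds are uniform in $H$. Indeed $r\partial_r$ acts on $e^{\pm i(t-\lambda)r}$ as $(t-\lambda)\partial_t$, and after an integration by parts it replaces $\omega$ by another fixed Schwartz function.

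Thus the kernel in \eqref{e:form} is $\lambda H$ times
\[
N_{\rm near}+N_0+e^{2i\lambda d}N_++e^{-2i\lambda d}N_-,
\]
up to a negligible error. Here $N_{\rm near}\ll1/d$ is supported in $d\ll\lambda^{-1/2}$. The other three amplitudes are supported in $\lambda^{-1/2}\le d<r_0$ and satisfy $|\nabla^lN|\ll_ld^{-1-l}$.

By Schur's test, $N_{\rm near}$ has norm $O(\lambda^{-1/2})$ on $L^2$. By Lemma \ref{l:ker}, $N_0$ contributes $O(\|b\|^2_{-1/2})$. For the oscillating terms, take the piece $d\asymp s$, localise $x$ and $y$ to balls whose radius is a small multiple of $s$, and rescale by $s$. The mixed derivative of $d$ in the two normal directions is $-1/\sinh d$. Freeze the two remaining variables and apply H\"ormander's $L^2$ bound for non-degenerate oscillatory integrals \cite[Theorem 2.1.1]{So}, in dimension one. This shows that the piece has norm $O(s(\lambda s)^{-1/2})$. The sum over dyadic $s$ is $O(\lambda^{-1/2})$, and (i) follows.

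\medskip
{\it Part (ii).} Let $1\le T\le\sqrt\lambda$, and let $u=P_Tu$ be a real function. We claim that
\begin{equation}\label{e:mult}
\Big|\int u\,\la b,K_\eps(x,x)\ra\Big|\ll(\delta T)^{1/2}\,\|u\|\,\|b\|_* .
\end{equation}
Assume $\|u\|=\|b\|_*=1$, so that $\|b\|\le\lambda^{1/4}$. The integral equals $\frac{2\pi}\lambda\sum_j\eps_j\int\la b,J_j\otimes uJ_j\ra$, and
\[
uJ_j=J(uf_j)-(0,\sqrt2f_j\nabla u/\lambda).
\]
By \eqref{e:edge2}, the last term contributes $O(\delta\|b\|T/\lambda)$, which is acceptable. Since
\[
(\Delta+\lambda^2)(uf_j)=(\lambda^2-\lambda_j^2)uf_j+2\nabla u\cdot\nabla f_j+f_j\Delta u,
\]
\eqref{e:edge2} also gives
\begin{equation}\label{e:comm}
\sum_j|\eps_j|\,\|uf_j\|^2\ll\delta\lambda,\qquad \sum_j|\eps_j|\,\|(\Delta+\lambda^2)(uf_j)\|^2\ll\delta\lambda^3T^2 .
\end{equation}

Let $\Pi_1$ project on the $f_k$ with $|\lambda_k-\lambda|\le1$. For dyadic $2\le H\le\sqrt\lambda$, let $\Pi_H$ project on those with $H/2<|\lambda_k-\lambda|\le H$, and let $\Pi_\infty$ project on the remaining ones. By \eqref{e:comm},
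\[
\sum_j|\eps_j|\,\|\Pi_H(uf_j)\|^2\ll\delta\lambda\min(1,T^2/H^2),\qquad \sum_j|\eps_j|\,\|J\Pi_\infty(uf_j)\|^2\ll\delta T^2 .
\]
The second bound uses $1+\lambda_k^2/\lambda^2\ll\lambda^{-3}(\lambda_k^2-\lambda^2)^2$ for $|\lambda_k-\lambda|\ge\frac12\sqrt\lambda$.

By \eqref{e:edge}, $|\eps_j|$ is dominated by a fixed rapidly decreasing function of $s_j$. So, by Cauchy--Schwarz and Part (i), $\Pi_H(uf_j)$ contributes
\[
\ll\frac1\lambda\sum_{j,k}|\eps_j|\,|b_{jk}|\,|\la\Pi_H(uf_j),f_k\ra|\ll(\delta H)^{1/2}\min(1,T/H).
\]
The sum of these bounds over $H$ is $O((\delta T)^{1/2})$. By Cauchy--Schwarz and \eqref{e:edge2}, $\Pi_\infty(uf_j)$ contributes
\[
\ll\lambda^{-1}(\delta\lambda)^{1/2}\|b\|\,\delta^{1/2}T\le\delta T\lambda^{-1/4}\le\delta T^{1/2}.
\]
This proves \eqref{e:mult}.

Put $F:=\la b,K_\eps(x,x)\ra$. By \eqref{e:mult} and duality, $\|P_TF\|^2\ll\delta T\|b\|_*^2$. Also $\|F\|\ll\delta\|b\|$. Hence
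\[
\|F\|_{-1/2}^2\ll\sum_{T\le\sqrt\lambda\text{ dyadic}}T^{-1}\|P_TF\|^2+\lambda^{-1/2}\|F\|^2\ll(\delta\log\lambda)\|b\|_*^2,
\]
and $\delta\log\lambda=100$. \qed

\section{Proof of Theorem \ref{t:qv}}\label{s:qv}

The notation in this section is local. We write $e(x)=e^{2\pi ix}$.

\subsection{Theta functions of two variables}

Identify $\OO\otimes\R$ with the algebra of matrices $\big(\begin{smallmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{smallmatrix}\big)$. The reduced norm is $N=|\alpha|^2-|\beta|^2$. Then $\M=\Gamma\backslash{\bf G}/{\bf K}$, where ${\bf G}={\rm SU}(1,1)$ acts on the unit disc and ${\bf K}$ is its diagonal subgroup. Let $\OO_0\subset\OO$ be the lattice of elements of trace zero. For an element of trace zero we write $\alpha=i\kappa$, with $\kappa$ real. With the form $N$, the lattices $\OO$ and $\OO_0$ are even, of signatures $(2,2)$ and $(1,2)$. Let $\OO^\#$ and $\OO_0^\#$ be their duals. As we are in a division algebra, $|N|\gg1$ on the non-zero elements of these duals.

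For $z=x+iy$ and $w=x'+iy'$ in the upper half-plane, put
\[
\zeta:=z-\bar w,\qquad u=u(z,w):=\frac{|\zeta|^2}{4yy'}=\cosh^2\frac{d(z,w)}2 .
\]
Integrals over $z$ and $w$ are taken with respect to hyperbolic area. Let $\mathcal F$ be the standard fundamental domain of ${\rm SL}_2(\Z)$. For $m\in\{0,2\}$ and cosets $\mu\in\OO^\#/\OO$, $\nu\in\OO_0^\#/\OO_0$, define
\[
\theta^m_\mu(g,h;z,w):=\sum_{\gamma\in\mu}\beta^me(z|\alpha|^2-\bar w|\beta|^2),\qquad
\Theta^m_\nu(g;z,w):=\sum_{v\in\nu}\beta^me(z\kappa^2-\bar w|\beta|^2).
\]
Here $g,h\in{\bf G}$, and the entries are those of $g^{-1}\gamma h$ in the first sum and of $g^{-1}vg$ in the second.

For $w=z$ these are Siegel theta functions with a harmonic polynomial. By \cite[Theorem 4.1]{Bo}, the vectors $(\theta^m_\mu)_\mu$ and $(\Theta^m_\nu)_\nu$ then transform under the metaplectic cover of ${\rm SL}_2(\Z)$ by unitary Weil representations. Their (holomorphic, antiholomorphic) weights are $(1,1+m)$ and $(\frac12,1+m)$. Also, $y\,\theta_0^0(g,h;z,z)$ is invariant under $\Gamma_0(D)$. An identity between functions holomorphic in $(z,\bar w)$ which holds for $w=z$ holds everywhere. So the same transformation laws hold when the group acts simultaneously on $z$ and $w$, with the holomorphic factor of automorphy taken at $z$ and the antiholomorphic one at $w$.

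Define a left-invariant operator on ${\bf G}$ by
\[
\sL f(g):=\frac\partial{\partial\bar c}\,f\Big(g\exp\big(\begin{smallmatrix}0&c\\ \bar c&0\end{smallmatrix}\big)\Big)\Big|_{c=0}.
\]
This is the Maass lowering operator, which acts as $\bar\partial$ in the disc. We pair the theta functions with one of two finite orthonormal systems $\Phi$ in $L^2(\Gamma\backslash{\bf G})$.
\begin{itemize}
\item[--] For $m=0$, $\Phi=\{f_k:0<\lambda_k\le T\}$.
\item[--] For $m=2$, $\Phi$ is a basis of the holomorphic quadratic differentials, lifted to ${\bf G}$, and we set $T=1$. Such a lift $\varphi$ satisfies $\sL\varphi=0$, and $\varphi(g)\beta(g^{-1}\gamma g)^2$ is right ${\bf K}$-invariant.
\end{itemize}
The tensors $Q$ in \eqref{e:qv2} are the real parts of holomorphic quadratic differentials. So in \eqref{e:qv2} we may replace $\int Q(\nabla f_j,\nabla f_j)$ by $|\int\varphi\,(\sL f_j)^2|$, with $\varphi\in\Phi$.

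Let $\Gamma'\subset\Gamma$ be a subgroup of finite index which fixes every $\mu$ and $\nu$ under conjugation. Put $\la F,\varphi\ra:=\int_{\Gamma'\backslash{\bf G}}F\varphi$, and
\[
\sS_4(z,w):=y\,y'^{1+m}\sum_{\mu,\varphi}\big|\la\theta^m_\mu(g,g;z,w),\varphi\ra\big|^2,\qquad
\sS_3(z,w):=y^{1/2}y'^{1+m}\sum_{\nu,\varphi}\big|\la\Theta^m_\nu(g;z,w),\varphi\ra\big|^2 .
\]
Both are invariant under the simultaneous action of ${\rm SL}_2(\Z)$.

Write $\gamma\in\mu$ as $\gamma=l+v$, with $l\in\frac12\Z$ and $v$ of trace zero. For given $l$, the set of possible $v$ is empty or a coset $\nu$. When $g=h$ we have $|\alpha|^2=l^2+\kappa^2$. Since $\sum_l|e(zl^2)|\ll1$ for $y\ge\frac12$, it follows that
\begin{equation}\label{e:43}
\sS_4\ll y^{1/2}\,\sS_3\qquad(y\ge\tfrac12).
\end{equation}

\subsection{The upper bound}

\begin{proposition}\label{p:upper}
For $U\ge2$, one has $\int_{z\in\mathcal F}\int_{u(z,w)\le U}\sS_4\ll\min(T,\sqrt U)\sqrt U$.
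\end{proposition}

\begin{proof}
Let $\bar\sS(z,w):=\int_0^1\sS_3(z+s,w+s)\,ds$. Let $\Theta_{\nu,n}$ be the part of $\Theta^m_\nu$ coming from the $v$ with $-N(v)=|\beta|^2-\kappa^2=n$. Only $v=0$ has $n=0$, and its term pairs to zero with $\varphi$. For fixed $\nu$ the values of $n$ are congruent modulo $1$, so Parseval's identity gives
\begin{equation}\label{e:pars}
\bar\sS=y^{1/2}y'^{1+m}\sum_{\nu,\varphi}\sum_{n\ne0}|\la\Theta_{\nu,n},\varphi\ra|^2 .
\end{equation}

We use the following facts from the hyperboloid model. If $n>0$, then $v$ determines a geodesic, its axis, and $\kappa=\sqrt n\,s$, where $s$ is the hyperbolic sine of the signed distance from $g{\bf K}$ to the axis. If $\ell$ is arc length along the axis, the area element is $ds\,d\ell$. If $n<0$, then $|\beta|^2=|n|\sinh^2\varrho$, where $\varrho$ is the distance from $g{\bf K}$ to the fixed point of $v$. Fix a relatively compact fundamental domain $\Omega$ for $\Gamma'$ and a Euclidean norm on the trace-zero space. Then $\kappa^2+|\beta|^2\asymp|v|^2$ for $g\in\Omega$.

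\medskip
{\it Step 1: $\bar\sS\ll1$ for $y\ge\frac12$, uniformly in $w$ and $T$.} Apply Bessel's inequality in \eqref{e:pars}, and use $(y'|\beta|^2)^{m/2}\ll e^{\pi y'|\beta|^2}$. This gives
\begin{equation}\label{e:pairs}
\bar\sS\ll y^{1/2}y'\sum_{\substack{v_1,v_2\in\OO_0^\#\setminus\{0\}\\N(v_1)=N(v_2)}}\int_\Omega e^{-2\pi y(\kappa_1^2+\kappa_2^2)-\pi y'(|\beta_1|^2+|\beta_2|^2)}\,dg .
\end{equation}
We must show that the sum is $O(y^{-1/2}/y')$.

Suppose first that $y'\ge1$. The integrand is at most $e^{-c(|v_1|^2+|v_2|^2)}e^{-y\kappa_1^2-y'|\beta_1|^2}$. If $n>0$, then $|\beta_1|^2\ge n\gg1$, and the integral of the last factor is $O(y^{-1/2}e^{-cy'})$. If $n<0$, then $\kappa_1^2\ge|n|\gg1$, and it is $O(e^{-cy}/y')$. Both bounds suffice.

Suppose now that $y'\le1$. Put $p=v_1-v_2$ and $q=v_1+v_2$. These vectors are not both zero, and the condition $N(v_1)=N(v_2)$ says that they are orthogonal for $N$. The integrand is at most $e^{-cy'(|p|^2+|q|^2)}e^{-y(\kappa_p^2+\kappa_q^2)}$. We claim that
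\begin{equation}\label{e:pq}
\int_\Omega e^{-y(\kappa_p^2+\kappa_q^2)}\,dg\ll\frac{y^{-1/2}}{(1+|p|)(1+|q|)} .
\end{equation}
Call $p$ {\em good} if $p\ne0$ and $-N(p)\ge c|p|^2$, for a small $c>0$. If $p$ is not good, then $\kappa_p^2\gg|p|^2$ on $\Omega$, because $2\kappa_p^2-N(p)\asymp|p|^2$. If neither vector is good, \eqref{e:pq} follows at once. If only $p$ is good, the integral is $O(e^{-c|q|^2}y^{-1/2}/|p|)$, and similarly if only $q$ is good. If both are good, their axes are perpendicular. Then $(s_p,s_q)$ are global coordinates, with area element $ds_p\,ds_q/(1+s_p^2+s_q^2)^{1/2}$, and the integral is $O(1/(y|p||q|))$. This proves \eqref{e:pq}.

It remains to count orthogonal pairs. If $p_0$ is primitive, the vectors of $\OO_0^\#$ orthogonal to it form a plane lattice of covolume $\asymp|p_0|$, whose shortest vector has length $\gg1$. So it has $O(R^2/|p_0|)$ points of norm at most $R$, whenever $R\gg|p_0|$. Writing $p=kp_0$, the number of orthogonal pairs with $0<|p|\le P$ and $|q|\le R$, where $P\le R$, is
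\[
\ll R^2\sum_{k\ge1}\ \sum_{|p_0|\le P/k}|p_0|^{-1}\ll P^2R^2 .
\]
By dyadic summation and symmetry,
\[
\sum_{p\perp q}\frac{e^{-cy'(|p|^2+|q|^2)}}{(1+|p|)(1+|q|)}\ll\frac1{y'} .
\]
The terms with $p=0$ or $q=0$ obey this bound by direct summation. Step 1 is proved. In particular,
\begin{equation}\label{e:crude}
\int_{\mathcal F}\int_{u\le U}y^{1/2}\,\sS_3\ll U\int_{1/2}^\infty y^{1/2}\,\frac{dy}{y^2}\ll U .
\end{equation}

\medskip
{\it Step 2: unfolding.} Let $n>0$. The stabiliser of $v$ in $\Gamma'$ acts cocompactly on the axis of $v$. Unfolding the sum over each $\Gamma'$-orbit of vectors $v$, and integrating in $\ell$, we get
\[
\la\Theta_{\nu,n},\varphi\ra=e(-\bar wn)\int_\R e(\zeta ns^2)\,A(s)\,ds .
\]
Here $A(s)$ is a finite sum of integrals $\int\varphi\beta^m\,d\ell$ over one period, and does not depend on $z,w$.

If $m=0$, then $((1+s^2)A')'+\lambda_k^2A=0$, where $\varphi=f_k$. The even part of $A$ is thus $A(0)\Psi$, where $\Psi$ solves the same equation with $\Psi(0)=1$ and $\Psi'(0)=0$. The quantity $(1+s^2)\Psi'^2+\lambda_k^2\Psi^2$ has derivative $-2s\Psi'^2$. So $|\Psi|\le1$, and then the equation gives $|\Psi(s)-1|\le T^2s^2$.

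If $m=2$, then $\sL$ annihilates both $\varphi$ and $\beta$ (see \eqref{e:L} below), so $\varphi\beta^2$ is a holomorphic function on the disc. Its average under translations along the axis is holomorphic and invariant, hence constant. So we may take $\Psi=1$.

In both cases there are numbers $c(\nu,n,\varphi)$, independent of $z$ and $w$, such that
\begin{equation}\label{e:unfold}
\la\Theta_{\nu,n},\varphi\ra=e(-\bar wn)\,n^{m/2}c(\nu,n,\varphi)\Big[(-2i\zeta)^{-1/2}+O\Big(y^{-1/2}\min\Big(1,\frac{T^2}{ny}\Big)\Big)\Big].
\end{equation}
Indeed the bracket is $\int e(\zeta\kappa^2)\Psi(\kappa/\sqrt n)\,d\kappa$, and ${\rm Im}\,\zeta\ge y$. Put $C(n):=\sum_{\nu,\varphi}|c(\nu,n,\varphi)|^2$.

\medskip
{\it Step 3: a uniform form of Hecke's bound.} We claim that
\begin{equation}\label{e:hecke}
\sum_{0<n\le X}C(n)\ll T\sqrt X\qquad\text{for all }X>0 .
\end{equation}
It suffices to treat the range $X\le n\le2X$. Let $Y:=A_0T^2/X$, where $A_0$ is a large constant, and let $\mathcal R$ be the region
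\[
0\le x\le1,\qquad Y\le y\le2Y,\qquad |x-x'|\le Y,\qquad 1/X\le y'\le2/X .
\]
On $\mathcal R$ we have $|\zeta|\le5Y$ and $u\ll T^2$. The bracket in \eqref{e:unfold} has modulus $\gg Y^{-1/2}$ there, if $A_0$ is large enough. By \eqref{e:pars},
\[
\bar\sS\gg\frac1{T\sqrt X}\sum_{X\le n\le2X}C(n)\qquad\text{on }\mathcal R .
\]
If $Y\ge\frac12$, Step 1 concludes. Otherwise, an ${\rm SL}_2(\Z)$-orbit has $O(1/Y)$ points in $\{0\le x\le1,\ y\ge Y\}$ \cite[Lemma 2.10]{Iw}. By the invariance of $\sS_3$ and \eqref{e:crude},
\[
\iint_{\mathcal R}\bar\sS=\iint_{\mathcal R}\sS_3\ll\frac1Y\int_{\mathcal F}\int_{u\ll T^2}\sS_3\ll\frac{T^2}Y .
\]
The measure of $\mathcal R$ is $\asymp T^2/Y$, so \eqref{e:hecke} follows.

\medskip
{\it Step 4: conclusion.} Let $y\ge\frac12$. By \eqref{e:unfold}, \eqref{e:hecke} and partial summation, the terms $n>0$ of \eqref{e:pars} contribute
\[
\ll y^{1/2}y'\Big(\frac T{|\zeta|\sqrt{y'}}+\frac1y\cdot\frac{T^2}{\sqrt y}\Big)\ll\frac T{\sqrt u}+\frac{T^2y'}y .
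\]
For $n<0$ we have $\kappa^2>|\beta|^2$, so $\kappa^2\gg|v|^2$ on $\Omega$. These terms contribute $O(y'e^{-cy})$. Together with Step 1, this gives
\[
\bar\sS\ll\frac T{\sqrt u}+\min\Big(1,\frac{T^2y'}y\Big).
\]
Let $(\varrho,\vartheta)$, with $|\vartheta|\le\pi$, be the polar coordinates of $w$ about $z$, the angle being measured from the upward direction. The area element is $2\,du\,d\vartheta$, and
\[
y/y'=\cosh\varrho-\sinh\varrho\cos\vartheta\ge u\sin^2(\vartheta/2).
\]
Hence $\int\bar\sS\,d\vartheta\ll T/\sqrt u$, and $\int_{u\le U}\bar\sS\ll T\sqrt U$. We integrate this against $y^{1/2}dy/y^2$ and use \eqref{e:43}, which gives the bound $T\sqrt U$. The bound $U$ follows from \eqref{e:43} and \eqref{e:crude}.
\end{proof}

\subsection{The spectral side}

We take the $f_j$ to be eigenfunctions of the Hecke operators attached to the elements of $\OO$ of every norm $n\ne0$. Let $\tau_j(n)$ be the eigenvalues, normalised by the factor $|n|^{-1/2}$. We need the following known results.
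\begin{itemize}
\item[(A)] (Jacquet--Langlands and Shimizu \cite{JL,Sh}; see also \cite{BJ,KNS}.) One has
\[
y\,\theta^0_0(g,h;z,z)=\sum_{j\ge0}f_j(g)f_j(h)F_j(z).
\]
For $j\ge1$, the functions $F_j(z)=4\sqrt y\sum_{n\ne0}\tau_j(n)K_{it_j}(2\pi|n|y)e(nx)$ are distinct, hence orthogonal, Hecke--Maass newforms on $\Gamma_0(D)$, with Laplace eigenvalues $\lambda_j^2=\frac14+t_j^2$. Here $K_{it}$ is the Bessel function.
\item[(B)] (Goldfeld--Hoffstein--Lieman \cite{GHL}.) For $j\ge1$,
\[
\cosh(\pi t_j)\,\|F_j\|^2_{L^2(\Gamma_0(D)\backslash\HH)}\gg1/\log(2+\lambda_j).
\]
Their theorem applies because newforms of squarefree level and trivial character are not dihedral.
\end{itemize}

Define $F_j(z,w)$ as the coefficient of $f_j(g)f_j(h)$ in $\frac\zeta{2i}\theta_0^0(g,h;z,w)$. It is holomorphic in $(z,\bar w)$, is invariant under $\Gamma_0(D)$, and equals $F_j(z)$ when $w=z$. The coefficients of $f_j(g)f_k(h)$ with $j\ne k$ vanish for $w=z$, hence everywhere. So
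\begin{equation}\label{e:spec}
\frac\zeta{2i}\,\theta^0_0(g,h;z,w)=\sum_jf_j(g)f_j(h)F_j(z,w).
\end{equation}
For $l\ge1$, the function $yy'\sum_\mu|\Delta_g^l\theta^0_\mu|^2$ is ${\rm SL}_2(\Z)$-invariant. For bounded $u$ it decays exponentially as $y\to\infty$, so it is bounded there. Consequently, for $j\ge1$, $F_j(z,w)$ decays faster than any power of $\lambda_j$, uniformly for bounded $u$. This justifies the termwise operations below.

\begin{lemma}\label{l:gutz}
If the complex numbers $b_j$, $j\ge1$, grow at most polynomially and $\Lambda\ge2$, then
\[
\sum_{0<\lambda_j\le\Lambda}|b_j|^2\ll\log\Lambda\int_{\Gamma_0(D)\backslash\HH}\int_{u\le2\Lambda^2}\frac1u\Big|\sum_{j\ge1}b_jF_j(z,w)\Big|^2 .
\]
\end{lemma}

\begin{proof}
Fix $z$, and let $\eta$ be the coordinate of $w$ in a disc model centred at $z$, so that $|\eta|^2=1-1/u$. The function $F_j(z,w)$ is antiholomorphic in $\eta$. Its Taylor series consists of the terms of the Taylor series of $F_j$ in $(\eta,\bar\eta)$ which do not contain $\eta$. Thus
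\[
F_j(z,w)=\sum_{k\ge0}\sL^kF_j\,\frac{\bar\eta^k}{k!},
\]
where $F_j$ is lifted to the group and $\sL^kF_j$ is evaluated at the frame defining $\eta$. The usual commutation relations for Maass operators give
\[
\la\sL^{k+1}F_j,\sL^{k+1}F_{j'}\ra_{L^2}=(\lambda_j^2+k(k+1))\,\la\sL^kF_j,\sL^kF_{j'}\ra_{L^2}.
\]
Average over the circle on which $u$ has a given value, and integrate over $z\in\Gamma_0(D)\backslash\HH$. For this inner product the $F_j(z,w)$ are orthogonal, with squared norms
\[
\|F_j\|^2\sum_{k\ge0}\Big(1-\frac1u\Big)^k\,\frac{\Gamma(k+\frac12)^2}{\pi\,k!^2}\prod_{i=0}^{k-1}\Big(1+\frac{t_j^2}{(i+\frac12)^2}\Big).
\]
All terms are positive, and the infinite product equals $\cosh(\pi t_j)$. If $\lambda_j\le\Lambda$ and $u,k\in[\Lambda^2,2\Lambda^2]$, the $k$th term of the sum is therefore $\gg\cosh(\pi t_j)/k$. By (B), the squared norm is $\gg1/\log\Lambda$ for such $j$ and $u$. It remains to integrate against $du/u$ over $[\Lambda^2,2\Lambda^2]$.
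\end{proof}

\begin{proof}[Proof of \eqref{e:qv1}]
Take $m=0$ and $b_j=\la f_j^2,\varphi\ra$, noting that $b_0=0$. By \eqref{e:spec},
\[
\frac1u\Big|\sum_jb_jF_j(z,w)\Big|^2=yy'\,|\la\theta_0^0(g,g;z,w),\varphi\ra|^2 .
\]
The sum of the right side over $\varphi\in\Phi$ is at most $\sS_4$. Since $\Gamma_0(D)$ has finite index in ${\rm SL}_2(\Z)$, Lemma \ref{l:gutz} and Proposition \ref{p:upper} give \eqref{e:qv1}.
\end{proof}

\begin{proof}[Proof of \eqref{e:qv2}]
The operators $\sL_g$ and $\sL_h$ act on the entries of $g^{-1}\gamma h$ by
\begin{equation}\label{e:L}
\sL_h\alpha=\beta,\qquad \sL_g\bar\alpha=-\beta,\qquad \sL_h\bar\alpha=\sL_g\alpha=\sL_g\beta=\sL_h\beta=0 .
\end{equation}
The summand of $\theta^0_0$ is $e(\bar wN(\gamma))\,e(\zeta|\alpha|^2)$. Hence
\[
\sL_g\sL_h\theta^0_0=-2\pi i\,\zeta\,(1+\zeta\partial_z)\,\theta^2_0 .
\]
Take $m=2$, $b_j=\la(\sL f_j)^2,\varphi\ra$ and $Z(z,w):=\la\theta_0^2(g,g;z,w),\varphi\ra$. Apply $\sL_g\sL_h$ to \eqref{e:spec}, set $g=h$, and pair with $\varphi$. This gives
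\[
\frac1u\Big|\sum_jb_jF_j(z,w)\Big|^2=4\pi^2\,yy'\,|\zeta\,(1+\zeta\partial_z)Z|^2 .
\]
The function $Z$ is holomorphic in $z$, and $|\zeta|\ge y$. By Cauchy's estimate, the right side is
\[
\ll\frac{y'|\zeta|^4}y\int_{d(z_1,z)\le1}|Z(z_1,w)|^2\ll u^2\int_{d(z_1,z)\le1}\sS_4(z_1,w).
\]
In the last integral $u(z_1,w)\le3u(z,w)$. Integrate over $z\in\Gamma_0(D)\backslash\HH$ and $u\le2\Lambda^2$, and use the invariance of $\sS_4$ to exchange the roles of $z$ and $z_1$. By Proposition \ref{p:upper} with $T=1$ and $U=6\Lambda^2$, the result is $O(\Lambda^5)$. Lemma \ref{l:gutz} now gives \eqref{e:qv2}.
\end{proof}

\end{document}
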